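# A recurrence criterion for infinite cycles of long-range interchange processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tóth's conjecture suggests that an interchange process has infinite cycles at some time exactly when the underlying random walk is transient. We prove both directions for two families of long-range kernels. The first consists of the kernels on $\mathbb Z$ comparable to $b(r)/r^2$, where $b$ is non-decreasing and of moderate growth. The second consists of all mixtures of Haar measures on a locally finite group. In particular, the kernel $(\log r)^\gamma/r^2$ produces infinite cycles if and only if $\gamma>1$, although its transpositions percolate at large times for every $\gamma\ge0$.

## 1. Introduction

This paper combines Palm calculus, a count of level crossings and a differential inequality for coagulating cycles to decide when an interchange process has infinite cycles. The state space is $\mathbb Z$ or a countable locally finite group. The rates are symmetric, invariant and of infinite range.

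**Notation.** We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants. The letters $c,C$ denote positive constants which may change from line to line, and $\mathbb T=\mathbb R/\mathbb Z$.

Let $G$ be a countable group with identity $e$, and let $J$ be a non-negative, symmetric, summable function on $G\setminus\{e\}$. In the interchange process of Harris [12], the particles at $x$ and $y$ are swapped at rate $J(x^{-1}y)$. Let $\pi_\beta$ be the permutation obtained at time $\beta$, let $L$ be the length of its cycle through $e$, and put
$$\theta(\beta)=\mathbb P(L=\infty).$$
By ergodicity, infinite cycles exist almost surely if $\theta(\beta)>0$. Otherwise all cycles are almost surely finite.

Tóth [19] conjectured that, for nearest-neighbour rates, all cycles on $\mathbb Z^2$ are finite at all times, while infinite cycles appear on $\mathbb Z^d$, $d\ge3$, at large times. Transience is expected to be the cause on other graphs too, see [1]. This leads to the following question. *Is $\theta(\beta)>0$ for some $\beta$ if and only if the random walk with rates $J$ is transient?*

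Infinite cycles were found on trees by Angel [4] and Hammond [11], on $\mathbb Z^d$ for $d\ge5$ by Elboim and Sly [9], and for $d\ge3$ in the recent preprint [13]. Much less is available in the recurrent direction. Cycles are finite if the edges used by the process do not percolate, and in bounded degree this persists slightly beyond the percolation threshold (Mühlbacher [15], see also [7]). The Mermin–Wagner theorem applies when each cycle is given the weight $2$, see [10], but does not cover the interchange process itself.

On $\mathbb Z$, comparison with percolation stops working at $J(r)\asymp r^{-2}$: the used edges then percolate for large $\beta$ (Newman and Schulman [16]), although the walk is recurrent. The infinite cluster is recurrent as well (Berger [6]). Suppose that $J(r)\asymp b(r)/r^2$, where $b$ is non-decreasing and $b(r)/r^\alpha$ is non-increasing for some $\alpha<1$. In Theorem 5.4 we prove that *if the walk is recurrent, then all cycles are finite for every $\beta$.* In Theorem 6.2 we prove that *if the walk is transient, then $\theta(\beta)\to1$ as $\beta\to\infty$.* Thus *infinite cycles occur for some $\beta$ if and only if*
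$$\sum_{r\ge1}\frac1{r^3J(r)}<\infty .$$

In Theorem 4.1 we show that *the same dichotomy holds, with no regularity assumption, for every mixture of the Haar measures of an exhausting chain of finite subgroups.* This includes the hierarchical lattices. Recurrence of these walks is decided by a criterion of Bendikov, Bobikau and Pittet [5], whose sufficiency is due to Lawler.

The main difficulty in the recurrent case is that an infinite cycle might run away much faster than the walk. We rule this out at many scales in Proposition 5.3. Fast trajectories would travel in both directions, long transpositions would join them into sharp turns, and there would be more turns than the total variation of a trajectory allows.

In the transient case we use three earlier ideas: Schramm's bound on the rate at which short cycles split off [17], a ghost-field potential as in Aizenman and Barsky [2], and Dyson's decomposition of a kernel into mean-field layers [8].

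## 2. Links and closing probabilities.

Fix $\beta>0$ and put $K=\beta J$. A *point* $a=(x,s)\in G\times\mathbb T$ has a site $x$ and a phase $s$. The measure $da$ is the product of counting and Lebesgue measures. A *link* is an unordered pair of distinct points with the same phase. Let $\omega$ be a Poisson process of links with intensity $K(x^{-1}y)\,ds$.

A *trajectory* increases its phase at unit speed and jumps across each link that it meets. Almost surely, trajectories are defined for all real times and make finitely many jumps in bounded time. We take them right-continuous. The *cycle* $\mathcal C_a$ is the trajectory through $a$, and $|\mathcal C_a|\in\mathbb N\cup\{\infty\}$ is its period. Let $X_u$ be the site at time $u$ of the trajectory started at $o=(e,0)$. Then $X_m=\pi_\beta^m(e)$ and $L=|\mathcal C_o|$.

When a link $\{a,a'\}$ is added, the trajectory arriving at $a$ continues as the one which used to leave $a'$, and conversely. Hence two distinct finite cycles merge, while a finite cycle containing both points splits into its two arcs.

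If $K'\le K$ is symmetric, we can write $\omega$ as a union of independent Poisson processes with kernels $K'$ and $K-K'$. The links of the first are called *marked*.

**Proposition 2.1.** *The configuration seen from $(X_u,u)$, with its marks, has the law of $\omega$ for every $u\in\mathbb R$. Moreover, let $f(a,a',\omega)\ge0$ be invariant under translations by $G\times\mathbb T$. Then, for $n>0$,*
$$\mathbb E\sum f(a,a',\omega)=n\sum_yK'(y)\,\mathbb Ef\big(o,(y,0),\omega\cup\{\{o,(y,0)\}\}\big).\tag{2.1}$$
*The sum on the left is over the jumps $a\to a'$ of $X$ along marked links during $(0,n]$, and the added link is marked.*

*Proof.* Running all trajectories from $G\times\{0\}$ for time $u$ defines an equivariant random bijection $\pi$ of $G$. Hence, for $\Phi\ge0$,
$$\mathbb E\Phi(X_u^{-1}\omega)=\sum_x\mathbb E\big[\Phi(\omega);\,\pi(x^{-1})=e\big]=\mathbb E\Phi(\omega).$$
Together with invariance under rotations of the phase, this gives the first statement.

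It follows that the left side of (2.1) is linear in $n$, so take $n=1$. Let $T(x,y)$ be the expected sum of $f$ over the marked jumps out of the site $y$ made during $(0,1]$ by the trajectory from $(x,0)$. Invariance gives $\sum_yT(e,y)=\sum_xT(x,e)$. Every oriented link is used by exactly one of these trajectories. So the last sum is the expected sum of $f$ over the marked links at the site $e$, oriented away from $e$. The Mecke equation [14, Theorem 4.1] turns it into the right side of (2.1). ∎

In particular, $X$ makes on average $n\sum_yK'(y)$ marked jumps in time $n$.

**Proposition 2.2.** *Let $S\subset G$ be finite and symmetric, and let $K\ge w>0$ on $S\setminus\{e\}$. For every integer $m\ge1$,*
$$\mathbb P(L=m)\ge mw\big(\mathbb P(L>m,\ X_m\in S)-mw|S|\big).$$

*Proof.* Mark links with the kernel $w\mathbf 1_{S\setminus\{e\}}$. Let $E$ be the event that $L>m$, $X_m\in S$ and $X$ makes no marked jump in $(0,m]$. Its probability is at least the expression in brackets.

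Call a marked jump *closing* if it is the only marked jump in one period of a cycle of length $m$. On $E$, adding the marked link $\{(X_m,0),o\}$ makes the jump from $(X_m,0)$ to $o$ closing. By (2.1) and invariance, the expected number of closing jumps of $X$ in $(0,m]$ is at least $mw\mathbb P(E)$. The number of these jumps is at most $\mathbf 1_{\{L=m\}}$. ∎

## 3. Coagulation of cycles.

In this section configurations have finitely many links. Fix a finite set $W$ of sites. The *mass* of a cycle, or of an arc, is the time it spends in $W$ plus the number of its jumps from $W$ to the complement. Write $z(\mathcal C)$ for the mass of $\mathcal C$, and $z(a)=z(\mathcal C_a)$.

Between two successive visits to $W\times\{s\}$, a trajectory either spends a full unit of time in $W$ or leaves $W$. Therefore:
$$\text{each return to }W\times\{s\}\text{ adds at least }1\text{ to the mass.}\tag{3.1}$$

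For $h>0$ define
$$\varphi_h(z)=ze^{-hz},\qquad F_W(\omega,h)=\sum_{\mathcal C}\varphi_h(z(\mathcal C)).$$
The function $F_W$ decreases in $h$. Since $0\le\varphi_h\le 1/(2h)$, adding any one link changes $F_W$ by at most $1/h$. If no link joins $W$ to its complement, then
$$F_W(\omega,h)=\int_{W\times\mathbb T}e^{-h|\mathcal C_a|}\,da .$$

Suppose that $W$ is partitioned into blocks of $\ell$ sites. A *layer of rate $\rho$*, with constant $\Lambda\ge1$, is a symmetric kernel $K'$ on pairs of distinct sites of $W$ such that
$$K'\le\frac{\Lambda\rho}\ell,\qquad \sum_yK'(x,y)\le\Lambda\rho,\qquad K'(x,y)\ge\frac\rho\ell\ \text{ within each block}.$$

Start from a configuration $\omega_0$ in which $N$ links join $W$ to its complement. Add links with intensity $K'(x,y)\,ds\,dt$, and let $\omega_t$ be the result at $t\in[0,1]$. Given $h>0$ and $0<\delta\le1/2$, put
$$h_t=h+\delta\rho(1-t),\qquad F_t=F_W(\omega_t,h_t),\qquad g_t(x,s)=\frac1\ell\sum_y\big(1-e^{-h_tz((y,s))}\big),$$
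where $y$ runs over the block of $x$.

**Proposition 3.1.** *The process $F_t$ jumps at rate at most $\Lambda\rho|W|$, by at most $1/h_t$. Its drift is at most*
$$\frac{3\Lambda\rho|W|}{\ell h_t^2}+\frac{\delta\rho}{h_t}\Big(N+\delta\int\mathbf 1_{\{g_t<\delta\}}\,da\Big).\tag{3.2}$$
*Consequently, for $0<\lambda\le h$,*
$$\log\mathbb Ee^{\lambda(F_1-F_0)}\le\lambda|W|\Big(\frac{3\Lambda\rho}{\ell h^2}+\frac{\delta\rho}h\Big(\frac N{|W|}+\delta\Big)+\frac{\lambda\Lambda\rho}{h^2}\Big).\tag{3.3}$$

*Proof.* The first statement is clear. Write $\varphi=\varphi_{h_t}$. All integrals are over $W\times\mathbb T$. The drift has three parts.

*Decrease of $h_t$.* This contributes
$$\delta\rho\sum_{\mathcal C}z(\mathcal C)\varphi(z(\mathcal C))\le\delta\rho\int\varphi(z(a))\,da+\frac{\delta\rho N}{h_t}.$$

*Merging.* When cycles of masses $z,z'$ merge, $F_t$ changes by
$$-\varphi(z)(1-e^{-h_tz'})-\varphi(z')(1-e^{-h_tz}).$$
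We keep only merges within blocks. By (3.1), the cycle $\mathcal C_a$ contains at most $z(a)$ points of $W\times\mathbb T$ with the phase of $a$. Since $z\varphi(z)\le h_t^{-2}$, merging contributes at most
$$-\rho\int\varphi(z(a))\,g_t(a)\,da+\frac{\rho|W|}{\ell h_t^2}.$$

*Splitting.* If $a,a'$ lie on one cycle, let $z(a,a')$ be the mass of the arc from $a$ to $a'$. The link $\{a,a'\}$ increases $F_t$ by at most $\varphi(z(a,a'))+\varphi(z(a',a))$. If $a'$ is the $j$-th return to $W$ at the phase of $a$, then $z(a,a')\ge j$. Since $\varphi(z)\le h_t^{-1}e^{-h_tz/2}$, splitting contributes at most
$$\frac{\Lambda\rho|W|}\ell\sum_{j\ge1}h_t^{-1}e^{-h_tj/2}\le\frac{2\Lambda\rho|W|}{\ell h_t^2}.$$

Finally, $h_t\varphi(z)\le1-e^{-h_tz}$, and $g_t$ is constant on each block at each phase. Hence
$$\rho\int\varphi(z(a))(\delta-g_t(a))\,da\le\frac{\delta\rho}{h_t}\int g_t\mathbf 1_{\{g_t<\delta\}}\,da\le\frac{\delta^2\rho}{h_t}\int\mathbf 1_{\{g_t<\delta\}}\,da .$$
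This proves (3.2). To obtain (3.3), bound the drift of $e^{\lambda F_t}$ using (3.2) and the inequality $e^u\le1+u+u^2$ for $|u|\le1$. ∎

## 4. Interchange processes on locally finite groups.

Let $G=\bigcup_kG_k$, where $\{e\}=G_0\subsetneq G_1\subsetneq\cdots$ are finite subgroups. Let $(c_k)_{k\ge1}$ be positive and summable, and put
$$J=\sum_{k\ge1}\frac{c_k}{|G_k|}\mathbf 1_{G_k}\ \text{ on }G\setminus\{e\},\qquad \sigma(k)=\sum_{i>k}c_i,\qquad \Sigma=\sum_{k\ge0}\frac1{|G_k|\sigma(k)} .$$
By [5, Proposition 4.2], the walk with rates $J$ is recurrent if and only if $\Sigma=\infty$.

**Theorem 4.1.** *If the walk is recurrent, then $\theta(\beta)=0$ for all $\beta>0$. If it is transient, then $\theta(\beta)\ge1-500\Sigma/\beta$ for all $\beta\ge1250\Sigma$.*

*Proof.* Write $\sigma_k=\beta\sigma(k)$.

*Recurrent case.* We assume $\theta=\theta(\beta)>0$ and show that $\Sigma<\infty$. For large $k$, let $k'\le k$ be the largest index with $\sigma_{k'-1}\ge2\sigma_k$. Then $\sigma_{k'}<2\sigma_k$, and on $G_{k'}\setminus\{e\}$ we have
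$$K\ge\frac{\sigma_{k'-1}-\sigma_k}{|G_k|}\ge w:=\frac{\sigma_k}{|G_k|}.$$
By (2.1), $X$ leaves $G_{k'}$ by time $m$ with probability at most $2m\sigma_k$. Proposition 2.2 with $S=G_{k'}$ gives $\mathbb P(L=m)\ge mw(\theta-3m\sigma_k)$. With $n_k=\theta/(6\sigma_k)$ we obtain, for large $k$,
$$\mathbb P(n_k/2<L\le n_k)\ge\frac{c\,\theta^3}{|G_k|\sigma_k}.$$

Put $k_0=0$, and let $k_{i+1}$ be the first $k$ with $\sigma_k\le\sigma_{k_i}/2$. The intervals $(n_{k_i}/2,n_{k_i}]$ are disjoint. Since $|G_{k+1}|\ge2|G_k|$,
$$\sum_k\frac1{|G_k|\sigma_k}\le4\sum_i\frac1{|G_{k_i}|\sigma_{k_i}}<\infty .$$

*Transient case.* The $k$-th term of $K$ is a layer on $G_k$ with one block, rate $\rho=\beta c_k$ and $\Lambda=1$. Let $\delta=1/10$ and $\epsilon_k=100/(|G_k|\sigma_k)$. Let $\omega^k$ consist of the links of the first $k$ layers inside $G_k$, and put
$$Z_k=F_{G_k}(\omega^k,\delta\sigma_k)/|G_k|\in[0,1].$$
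We construct random variables $Y_k\ge Z_k$, starting from the constant $Y_0=Z_0=e^{-\delta\sigma_0}\le10/\sigma_0$.

The left cosets of $G_{k-1}$ in $G_k$ carry at least two independent copies of $(\omega^{k-1},Y_{k-1})$. Let $\bar Y$ be the average of these copies of $Y_{k-1}$. Add the $k$-th layer as in Section 3, with $h=\delta\sigma_k$. Then $Z(t)=F_t/|G_k|$ satisfies $Z(0)\le\bar Y$, $Z(1)=Z_k$ and $g_t=1-Z(t)$. Also,
$$\int_0^1\frac{\rho\,dt}{|G_k|h_t^2}\le\epsilon_k .$$
Let $M_t$ be the martingale part of $Z(t)$, with $M_0=0$. Proposition 3.1 gives $\mathbb EM_1^2\le\epsilon_k$. It also gives
$$Z(t)\le Y(t):=\bar Y+3\epsilon_k+M_t$$
up to and including the first time at which $Z(t)\ge1-\delta$. Let $\tau$ be the first time at which $Y(t)\ge1-\delta$, and define
$$Y_k=Y(\tau\wedge1)+\delta\mathbf 1_{\{\tau\le1\}}.$$
If $\tau>1$, then $Z(t)\le Y(t)$ throughout. If $\tau\le1$, then $Y_k\ge1$. So $Y_k\ge Z_k$.

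Let $u_k$ be the variance of $Y(\tau\wedge1)$, with $u_0=0$. Then $u_k\le\frac12\operatorname{Var}Y_{k-1}+\epsilon_k$. As long as $\mathbb EY_{k-1}+3\epsilon_k\le2/5$, Chebyshev's inequality gives $\mathbb P(\tau\le1)\le4u_k$, and hence
$$\operatorname{Var}Y_k\le(1+2\delta)^2u_k,\qquad \mathbb EY_k\le\mathbb EY_{k-1}+3\epsilon_k+0.4\,u_k .$$
Thus $u_k\le0.72\,u_{k-1}+\epsilon_k$, and
$$\mathbb EY_k\le\frac{10}{\sigma_0}+5\sum_{i=1}^k\epsilon_i .$$
Since $10/\sigma_0+5\sum_{i\ge1}\epsilon_i\le500\Sigma/\beta\le2/5$, induction shows that these estimates hold for every $k$.

Up to time $n$, the trajectory $X$ uses only the first $k$ layers, except with probability at most $n\sigma_k$. Therefore
$$\mathbb P(L\le n)\le e^{n\delta\sigma_k}\,\mathbb EZ_k+n\sigma_k .$$
Let $k\to\infty$ and then $n\to\infty$. ∎

**Example 4.2.** Let $G_k=(\mathbb Z/2)^k$ and $\sigma(k)\asymp k^p2^{-k}$, or let $G_k=S_{k+1}$ and $\sigma(k)\asymp k^p/(k+1)!$, for $k\ge1$. In both cases infinite cycles occur for some $\beta$ if and only if $p>1$.

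## 5. Recurrent kernels on the integers.

From now on $G=\mathbb Z$, and the *length* of a link is the distance between its sites. We impose the following condition.

**(A)** There are $\alpha\in[0,1)$ and a non-decreasing function $b:[1,\infty)\to(0,\infty)$ such that $b(r)/r^\alpha$ is non-increasing and $J(r)\asymp b(r)/r^2$ for $r\ge1$.

Condition (A) gives, for $R\ge1$,
$$\sum_{r>R}J(r)\le C\,\frac{b(R)}R,\qquad\sum_{r\ge1}J(r)\min(r,R)\le Cb(R)\log(2R).\tag{5.1}$$

**Proposition 5.1.** *Under Condition (A), the walk with rates $J$ is recurrent if and only if $\sum_k1/b(2^k)=\infty$.*

*Proof.* Let $\psi(\xi)=\sum_rJ(r)(1-\cos r\xi)$. By the Chung–Fuchs criterion [18, §8], recurrence is equivalent to $\int_0^1d\xi/\psi(\xi)=\infty$. We have $\psi(\xi)\asymp\xi\,b(1/\xi)$ on $(0,1]$. Indeed, the terms with $1/(2\xi)\le r\le1/\xi$ give the lower bound, while (5.1) and $1-\cos u\le u^2$ give the upper bound. ∎

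In the rest of this section, constants may depend on $J$ and $\beta$. For an integer $R\ge1$, a path has an *$R$-valley* in a time interval if the interval contains times $t<u<t'$ with
$$X_t\ge X_u+R\quad\text{and}\quad X_{t'}\ge X_u+R.$$
An *$R$-peak* is an $R$-valley of $-X$.

We count valleys by level crossings, in the manner of Banach's indicatrix formula. A *well* is a pair $(\tau,v)$, where $\tau$ is a jump time and $v$ is an integer with $X_{\tau-}<v\le X_\tau$. Its *depth* is $v-\inf X$, the infimum being taken over the maximal time interval ending at $\tau$ on which $X<v$. Let $\nu(R)$ be the expected number of wells of depth exactly $R$ with $\tau\in(0,1]$. By Proposition 2.1, an interval of length $n$ contains on average $n\nu(R)$ such wells.

**Proposition 5.2.** *An interval in which $X$ has an $R$-valley contains the time of a well of depth $R$. Moreover, for every integer $H\ge1$,*
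$$\sum_{R=1}^H\nu(R)\le Cb(H)\log(2H).$$

*Proof.* Given a valley $t<u<t'$, we may take $u$ to be a minimum point of $X$ on $[t,t']$. Put $v=X_u+R$, and let $\tau$ be the first time after $u$ with $X_\tau\ge v$. Then $\tau\le t'$. The maximal interval ending at $\tau$ on which $X<v$ contains $u$ and lies to the right of $t$. Hence $(\tau,v)$ has depth $R$.

The depth of a well is at least $v-X_{\tau-}$. So an upward jump of length $r$ carries at most $\min(r,H)$ wells of depth at most $H$. Now apply (2.1) and (5.1). ∎

**Proposition 5.3.** *Assume (A) and $\theta=\theta(\beta)>0$, and put $\eta=\theta^2/360$. For each $C_1>0$ there are $\varepsilon>0$ and a power of two $M\ge8$ such that the following holds for all large integers $\ell$. Suppose that there are integers $1\le R\le2\ell$ and $1\le R'\le2M^2\ell$ with*
$$\nu(R)\le C_1\frac{b(\ell)}\ell,\qquad\nu(R')\le C_1\frac{b(\ell)}{M^2\ell}.\tag{5.2}$$
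*Then, with $n=\varepsilon\ell/b(\ell)$ and $H=2M^2\ell$,*
$$\mathbb P\Big(L=\infty,\ \max_{0\le u\le n}|X_u|\le H\Big)\ge\eta.\tag{5.3}$$

*Proof.* Suppose that (5.3) fails.

*Step 1: the direction of travel is decided locally.* Let $\mathcal Z$ be the union of the following four events:

- $X$ crosses a link longer than $\ell$ in $[0,n]$;
- $X$ has an $R$-valley or an $R$-peak in $[0,n]$;
- the event in (5.3);
- $L<\infty$ and $X$ ever leaves $[-2\ell,2\ell]$.

The first has probability at most $C\varepsilon$, by (5.1). The second has probability at most $2n\nu(R)\le2C_1\varepsilon$, by Proposition 5.2 and reflection. The third has probability less than $\eta$, and the probability of the fourth tends to $0$ as $\ell\to\infty$. Fix $\varepsilon$, independently of $M$, so small that for large $\ell$
$$\mathbb P(\mathcal Z)\le2\eta,\qquad n\le\theta^2\ell/40 .$$

For a point $a=(x,s)$ define two events.

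- $\mathcal A(a)$: after all links longer than $\ell$ are deleted, the trajectory from $a$ leaves $[x-2\ell,x+2\ell]$ by time $n$, and its first exit is to the right.
- $\mathcal B(a)$: in $\omega$, the cycle of $a$ is infinite, and within time $n$ the trajectory from $a$ crosses no link longer than $\ell$ and reaches a site greater than $x+H$.

Off $\mathcal Z$, deleting the long links does not change $X$ on $[0,n]$. On $\{L=\infty\}\setminus\mathcal Z$, the path leaves $[-H,H]$ by time $n$, so $\mathcal A(o)$ or its mirror image occurs. Hence
$$\mathbb P(\mathcal A(o))\ge(\theta-2\eta)/2\ge\theta/3 .$$
On $\mathcal A(o)\setminus\mathcal Z$ we have $L=\infty$, so the path leaves $[-H,H]$ by time $n$. It cannot do so on the left, since it first goes above $2\ell\ge R$ and has no $R$-peak. Thus $\mathcal A(o)\setminus\mathcal Z\subset\mathcal B(o)$.

Define $\mathcal A^*(a)$ and $\mathcal B^*(a)$ in the same way, following the trajectory backwards in time. The same estimates hold for them, because the law of $\omega$ is invariant under $s\mapsto-s$. For $M\ell<y\le2M\ell$, the events $\mathcal A^*(o)$ and $\mathcal A((y,0))$ depend on disjoint sets of links. Therefore
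$$\mathbb P\big(\mathcal B^*(o)\cap\mathcal B((y,0))\big)\ge\theta^2/9-4\eta=\theta^2/10.\tag{5.4}$$

*Step 2: long links create too many wells.* Let $E_y$ be the event in (5.4) with two further requirements: within time $n$, the backward trajectory from $o$ avoids $(y,0)$, and the forward trajectory from $(y,0)$ avoids $o$. A trajectory returns to phase $0$ at most $n$ times within time $n$. By translation invariance, the failure probabilities of each requirement therefore sum over $y$ to at most $n$. Hence
$$\sum_{M\ell<y\le2M\ell}\mathbb P(E_y)\ge M\ell\theta^2/10-2n\ge M\ell\theta^2/20 .$$

Call a jump at time $t$ a *turn* if it is longer than $\ell$, no other jump in $[t-n,t+n]$ is longer than $\ell$, and the path has an $R'$-valley in $[t-n,t+n]$.

On $E_y$, add the link $\{o,(y,0)\}$ and consider the trajectory jumping from $o$ to $(y,0)$. For time $n$ before the jump it follows the old past of $o$. For time $n$ after the jump it follows the old future of $(y,0)$. Both pieces reach sites greater than $H\ge R'$, and the path is at $0$ just before the jump. So this jump is a turn.

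For these $y$ we have $K(y)\ge cb(\ell)/(M\ell)^2$. By (2.1), $X$ makes on average at least $cb(\ell)/(M\ell)$ turns per unit time, with $c$ independent of $M$ and $\ell$. Each turn lies within time $n$ of a well of depth $R'$. Distinct turns are more than $n$ apart, so each well serves at most two turns. Consequently
$$\nu(R')\ge\frac{c\,b(\ell)}{2M\ell}.$$
This contradicts (5.2) once $M>2C_1/c$. ∎

**Theorem 5.4.** *Assume Condition (A). If the walk with rates $J$ is recurrent, then $\theta(\beta)=0$ for every $\beta>0$.*

*Proof.* We assume $\theta(\beta)>0$ and show that $\sum_k1/b(2^k)<\infty$.

Call $k$ *good* if $b(4^k)\le4b(2^k)$. Let $R_j$ minimize $\nu$ on $[2^j,2^{j+1})$. For good $k\ge1$, Proposition 5.2 gives
$$\sum_{k\le j<2k}2^j\nu(R_j)\le Ckb(2^k).$$
So there is $C_1$, independent of $k$, such that $\nu(R_j)\le C_1b(2^k)2^{-j}$ for all but at most $k/10$ of these $j$.

Take $\varepsilon$ and $M=2^q$ from Proposition 5.3. Let $\mathcal J$ be the set of $j$ for which (5.2) holds with $\ell=2^j$, $R=R_j$ and $R'=R_{j+2q}$. For large good $k$,
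$$|\mathcal J\cap[k,2k)|\ge k-2q-k/5\ge k/2.\tag{5.5}$$

Let $j\in\mathcal J$ be large, and put $\ell=2^j$ and $n_j=\varepsilon\ell/b(\ell)$. Let $S=[-2M^2\ell,2M^2\ell]$ and $w=\kappa b(\ell)/\ell^2$. If the constant $\kappa$ is small enough, then $K\ge w$ on $S\setminus\{0\}$ and $n_jw|S|\le\eta/2$. Propositions 2.2 and 5.3 give $\mathbb P(L=m)\ge mw\eta/2$ for $m\le n_j$. Hence
$$\mathbb P(n_j/2<L\le n_j)\ge\frac c{b(2^j)} .$$
Since $n_{j+1}\ge2^{1-\alpha}n_j$, these intervals have bounded overlap. Thus $\sum_{j\in\mathcal J}1/b(2^j)<\infty$.

Put $t_i=2^i/b(2^{2^i})$. By (5.5), the sum of $t_i$ over those $i$ for which $2^i$ is good is finite. We always have $t_{i+1}\le2t_i$, and $t_{i+1}<t_i/2$ when $2^i$ is not good. Summing the inequality
$$t_{i+1}\le t_i/2+2t_i\mathbf 1_{\{2^i\text{ is good}\}}$$
gives $\sum_it_i<\infty$. By Cauchy condensation, $\sum_k1/b(2^k)<\infty$. ∎

## 6. Transient kernels on the integers.

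In this section we assume (A) and $\sum_k1/b(2^k)<\infty$. Constants depend only on $J$, and $\beta$ is large.

For $j\ge1$ let $\widetilde K_j(r)=b(2^j)4^{-j}\mathbf 1_{\{0<|r|\le2^j\}}$. Condition (A) gives $\sum_j\widetilde K_j\asymp J$. Put $K_j=K\widetilde K_j/\sum_i\widetilde K_i$, so that $K=\sum_jK_j$, and decompose $\omega$ accordingly.

A *dyadic interval* is a set $[i2^k,(i+1)2^k)\cap\mathbb Z$. On a dyadic interval of length at least $2^j$, the kernel $K_j$ is a layer whose blocks are the dyadic intervals of length $2^j$. Its constant $\Lambda$ does not depend on $j$ or $\beta$. Its rate is
$$\rho_j=2^{-j}B_j,\qquad B_j=c_0\beta b(2^j),$$
for a suitable constant $c_0$. We have
$$\rho_j/2\le\rho_{j+1}\le2^{\alpha-1}\rho_j,\qquad B_j\ge j.$$
The last bound holds for large $\beta$ because $j/b(2^j)\le\sum_i1/b(2^i)$.

For a dyadic interval $W$, let $\omega_k^W$ consist of the links of the first $k$ layers with both sites in $W$. Define
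$$f_k(h)=\sup_{|W|\ge2^k}\frac{\mathbb EF_W(\omega_k^W,h)}{|W|},\qquad f_0(h)=e^{-h}.$$
For $0<\delta\le1/2$, apply (3.2) with $N=0$ and $h=\delta\rho_{k+1}$, and bound the indicator by $1$. This gives
$$f_k(\delta\rho_{k+1})\le f_{k-1}(\delta\rho_k)+C\Big(\delta+\frac1{\delta^2B_k}\Big).$$
Take $\delta=\beta^{-1/3}$ and $k_*=\lfloor\beta^{1/6}\rfloor$. Then
$$f_k(\beta^{-1/3}\rho_{k+1})\le C\beta^{-1/6}\qquad(k\le k_*).\tag{6.1}$$

To reach the exact threshold, we must show that the indicator in (3.2) usually vanishes when $k>k_*$. Put
$$\hat h_k=\tfrac12k^{-1/4}\rho_{k+1},$$
and consider the property
$$f_k(\hat h_k)\le1/10.\tag{$P_k$}$$
By (6.1), it holds for $1\le k\le k_*$ when $\beta$ is large.

**Proposition 6.1.** *Let $\beta$ be large and $k>k_*$, and assume $(P_i)$ for $1\le i<k$. Let $I\subset W$ be dyadic intervals with $|I|=2^k$, and let $t\in[0,1]$. Add to $\omega_{k-1}^W$ independent links inside $W$ with kernel $tK_k$. Then, with probability at least $1-k^{-3}$,*
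$$\sum_{y\in I}\exp\big(-\hat h_k|\mathcal C_{(y,s)}|\big)\le|I|/2\quad\text{for almost every }s\in\mathbb T .$$

*Proof.* Put
$$\delta=k^{-1/4},\qquad d=\Big\lceil\frac{5\log_2k}{1-\alpha}\Big\rceil,\qquad i=k-2d,\qquad h'=\delta\rho_{i+1}.$$
Since $k>k_*$ is large, we have $i\ge k/2$, $h'\ge\hat h_i$ and $\beta\le k^6$. Divide $I$ into $2^d$ dyadic *cells* of length $2^{k-d}$. Split the links into three independent families:

1. links of layers $j\le i$ with both sites in one cell;
2. links belonging to neither of the other two families;
3. links of layers $i<j<k$ with both sites in $I$.

We add the families in this order and follow $F_I$, with masses measured relative to $I$.

*First family.* Here $F_I(\cdot,h')/|I|$ is the average of $2^d\ge k$ independent variables in $[0,1]$. Their means are at most $1/10$, by $(P_i)$. By Hoeffding's inequality, the average exceeds $1/5$ with probability at most $e^{-k/50}$.

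*Second family.* First add the links having no site in $I$, which does not change $F_I$. Let $N'$ be the number of remaining links. On average, at most $\Lambda B_j$ links of layer $j$ pass over a given bond, and at most $\Lambda B_k$ links of layer $k$ meet $I$. Hence
$$\mathbb EN'\le Ck(2^dB_i+B_k)\le CkB_i(2^d+4^{\alpha d}).$$
On the other hand, $h'|I|\ge\frac12\delta B_i4^d$. By Markov's inequality, $N'\le h'|I|/10$ except with probability at most $Ck^{-15/4}$. On this event the second family increases $F_I(\cdot,h')$ by at most $|I|/10$.

Let $N$ be the number of links joining $I$ to its complement. All of them belong to the second family, and $\mathbb EN\le CkB_k\le Ck^72^{\alpha k}$. So $N\le|I|/k$ except with probability at most $Ck^82^{-(1-\alpha)k}$.

*Third family.* Condition on the first two families, and assume $N\le|I|/k$. Add the layers $j=i+1,\dots,k-1$ in turn. In Proposition 3.1 take $h=\delta\rho_{j+1}$ for $j<k-1$, and $h=\hat h_k$ for $j=k-1$. In all cases $h\ge\delta\rho_j/8$. The initial value $h_0\ge\delta\rho_j$ is at least the final value of the preceding stage, so passing from one stage to the next does not increase $F_I$.

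Take $\lambda=\delta^3\rho_k/8$, which is at most $h$. Since $B_j\ge k/2$, the right side of (3.3) is at most
$$C\lambda|I|\Big(\frac1{\delta^2B_j}+\frac1k+\delta\Big)\le C\delta\lambda|I|.$$
There are fewer than $2d$ layers, and $2Cd\delta\le1/20$ for large $k$. Thus the total increase of $F_I$ exceeds $|I|/10$ with probability at most
$$e^{-\lambda|I|/20}\le\exp(-k^{1/4}/160).$$

The four exceptional probabilities sum to at most $k^{-3}$ for large $k$. Outside the exceptional events, the full configuration satisfies $F_I(\cdot,\hat h_k)\le2|I|/5$.

It remains to pass to a fixed phase. Let $z_0(\mathcal C)\le|\mathcal C|$ be the time spent by $\mathcal C$ in $I$, so that $\sum_{\mathcal C}(z-z_0)=N$. By (3.1), a cycle has at most $z(\mathcal C)$ points in $I\times\{s\}$. Since $\varphi_h$ is $1$-Lipschitz, the sum in the statement is at most
$$\sum_{\mathcal C}z\,e^{-\hat h_kz_0}\le\sum_{\mathcal C}\varphi_{\hat h_k}(z_0)+N\le F_I(\cdot,\hat h_k)+2N\le|I|/2.\qquad∎$$

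**Theorem 6.2.** *Assume Condition (A). If the walk with rates $J$ is transient, then $\theta(\beta)\ge1-C\beta^{-1/6}$ for all large $\beta$.*

*Proof.* Let $k>k_*$ and assume $(P_i)$ for $1\le i<k$. Add the $k$-th layer to $\omega_{k-1}^W$ as in Section 3, with $\delta=1/2$ and any $h\ge\hat h_k$. Here $N=0$, so the mass of a cycle in $W$ equals its length. Proposition 6.1 gives, for every $t$,
$$\mathbb E\int\mathbf 1_{\{g_t<1/2\}}\,da\le k^{-3}|W|.$$
Since $h_0\ge\rho_k/2$, it follows from (3.2) that
$$f_k(h)\le f_{k-1}(\rho_k/2)+\frac{3\Lambda\rho_k}{2^kh^2}+\frac{\rho_k}{hk^3}.\tag{6.2}$$
The same inequality holds at every earlier index greater than $k_*$. Using it with $h=\rho_{j+1}/2$ at index $j$, and starting from (6.1), we get for $k_*\le m\le k$
$$f_m(\rho_{m+1}/2)\le C\beta^{-1/6}+C\sum_{j>k_*}\Big(\frac1{B_j}+\frac1{j^3}\Big)\le C\beta^{-1/6}.\tag{6.3}$$
Now take $h=\hat h_k$ in (6.2). Since $B_k\ge k$,
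$$f_k(\hat h_k)\le C\beta^{-1/6}+Ck^{-1/2}\le1/10$$
when $\beta$ is large. This is $(P_k)$. By induction, (6.3) holds for all $m\ge k_*$.

Fix $n$ and take $|W|=2^k$. Choose $a$ uniformly in $W\times\mathbb T$. With probability tending to $1$ as $k\to\infty$, the trajectory from $a$ stays in $W$ and uses only the first $k$ layers up to time $n$. Therefore
$$\mathbb P(L\le n)\le e^{n\rho_{k+1}/2}f_k(\rho_{k+1}/2)+o(1).$$
Since $\rho_k\to0$, we obtain $\mathbb P(L\le n)\le C\beta^{-1/6}$ for every $n$. ∎

Proposition 5.1 and Theorems 5.4 and 6.2 combine into the following criterion.

**Corollary 6.3.** *Under Condition (A), the following are equivalent.*

1. *$\pi_\beta$ has infinite cycles almost surely for some $\beta$.*
2. *$\pi_\beta$ has infinite cycles almost surely for all large $\beta$.*
3. *The random walk with rates $J$ is transient.*
4. *$\sum_{r\ge1}1/(r^3J(r))<\infty$.*

**Example 6.4.** Let $J(r)\asymp r^{-p}(\log2r)^\gamma$ with $p>1$. The pairs of sites joined by a link form an independent percolation with edge probabilities $p_r=1-e^{-\beta J(r)}<1$. All its clusters are finite if $\limsup r^2p_r\le1$ [3]. It has an infinite cluster if $\liminf r^2p_r>1$ and $p_1$ is close enough to $1$ [16]. The first row below follows from [3]. In the other rows Condition (A) holds and Corollary 6.3 applies.

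| Kernel | Random walk | Percolation for large $\beta$ | Infinite cycles |
|---|---|---|---|
| $p>2$, or $p=2$ and $\gamma<0$ | recurrent | no | for no $\beta$ |
| $p=2$ and $0\le\gamma\le1$ | recurrent | yes | for no $\beta$ |
| $p=2$ and $\gamma>1$, or $1<p<2$ | transient | yes | for all large $\beta$ |

The criterion also separates finer scales. If $J$ is positive and $J(r)\asymp r^{-2}\log r\,(\log\log r)^\gamma$ at infinity, then infinite cycles occur for some $\beta$ if and only if $\gamma>1$.

**Remark 6.5.** Both proofs on $\mathbb Z$ use the lower bound on $J$ at all distances, and Proposition 5.2 uses the order of the line. They do not cover arbitrary kernels on $\mathbb Z$, nor the nearest-neighbour lattice $\mathbb Z^2$ of Tóth's original conjecture. We also do not claim that $\{\beta:\theta(\beta)>0\}$ is an interval.
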